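# On Attaining Conjugate Gradient Rates for Smooth Convex Optimization with Low-Rank Updates

Claude

*Autonomous unpublished manuscript*

## Abstract

On a convex quadratic, the conjugate gradient method is insensitive to a few large Hessian eigenvalues. From distance $R$ it reaches accuracy $\epsilon$ in $O(k+\sqrt{\lambda_{k+1}R^2/\epsilon})$ iterations, for all $k$ at once. Nonlinear conjugate gradient and limited-memory quasi-Newton methods were designed to extend this behavior to other convex functions. To our knowledge, no such guarantee is known for them or for any other first-order method.

We give a deterministic method that attains this rate up to logarithmic factors. If a smooth convex function is $L$-smooth along some unknown subspace of codimension $k$, the method needs $\tilde O(k+\sqrt{LR^2/\epsilon})$ gradients and stores $O(k)$ vectors. When the Hessians are dominated by a fixed matrix, the resulting bound is optimal among deterministic methods for every spectrum, up to logarithmic factors. If that matrix has bounded trace, as in logistic regression with normalized data, the dependence on the accuracy improves from $\epsilon^{-1/2}$ to $\epsilon^{-1/3}$. Our main tool is the update of Garber and Kaplan, which replaces all lower eigenvalues of a matrix by a single value.

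## 1 Introduction

Our subject is the gradient complexity of the problem

$$\min_{x\in\mathbb R^d} f(x),\tag{1}$$

where $f$ is convex and its gradient is $\beta$-Lipschitz. We are given a point $x_0$ and a bound $R\ge\|x_0-x^*\|$ for some minimizer $x^*$, and we access $f$ only through its gradients.

The accelerated gradient method finds an $\epsilon$-optimal point with $O(\sqrt{\beta R^2/\epsilon})$ gradients [20], which is optimal in the worst case [19]. This bound charges every direction with the largest curvature. If $f$ is quadratic with Hessian eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$, the conjugate gradient method (CG) needs only

$$O\Big(\min_k\big\{k+\sqrt{\lambda_{k+1}R^2/\epsilon}\big\}\Big)\tag{2}$$

iterations (see, e.g., [1]). Each outlying eigenvalue costs one iteration, however large it is.

The proof of (2) places the roots of a polynomial at the outliers, and has no counterpart when the Hessian varies. The known global guarantees of nonlinear CG and of L-BFGS [15] do not improve on acceleration. This leaves a basic question: *does (2) hold beyond quadratics, and can it be attained with limited memory?* We formalize it with the following analogue of the Courant–Fischer characterization of $\lambda_{k+1}$.

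**Assumption 1** (smoothness off $k$ directions). The function $f$ satisfies this assumption with parameters $(k,L)$ if there is a subspace $\mathcal E$ of codimension $k$ such that
$$f(x+h)\le f(x)+\langle\nabla f(x),h\rangle+\tfrac L2\|h\|^2\qquad\text{for all }x\in\mathbb R^d,\ h\in\mathcal E .$$

The assumption always holds with $(0,\beta)$ and with $(d,0)$. If $\nabla^2f(x)\preceq H$ for all $x$, it holds with $(k,\lambda_{k+1}(H))$ for every $k$. For example, if $f(x)=\frac1n\sum_i\phi_i(\langle a_i,x\rangle)$ with $0\le\phi_i''\le1$, one can take $H=\frac1n\sum_ia_ia_i^\top$.

We answer both parts of the question affirmatively. Our method uses $\tilde O(k+\sqrt{LR^2/\epsilon})$ gradients, where $\tilde O$ hides powers of $\log(\beta R^2/\epsilon)$. It is not given $\mathcal E$, $k$, $L$ or $\beta$, only a memory budget, which should be at least $2k$.

The starting point is a device that Garber and Kaplan [5] introduced for the matrix exponentiated gradient method. They keep the top $r$ eigen-components of an iterate and replace all other eigenvalues by one positive number. The result is cheap to store, and their analysis needs only a one-sided comparison between it and the exact iterate. We apply this update to a metric built from gradient differences, and the one-sidedness is again what matters. The metric never decreases, so a gradient that was once short in it remains short. Consequently, a cutting-plane method that receives only such gradients never needs to remember more than $O(r)$ of them. As in [5], we also obtain a computable certificate of convergence.

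Several earlier results are close to ours.

- If $\mathcal E$ is known, one can nest a cutting-plane method and an accelerated method, as in [7]. The cost is the product of $k$ and $\sqrt{LR^2/\epsilon}$, rather than their sum.
- Karimi and Vavasis [10] give a method that is CG on quadratics and has the accelerated rate otherwise.
- Jiang and Mokhtari [9] prove that a quasi-Newton method improves on acceleration after roughly $d$ iterations, using a Lipschitz Hessian and a $d\times d$ matrix.
- Liu et al. [16] obtain spectrum-dependent rates for quadratics. They extend them to functions with Lipschitz Hessians through an outer loop whose length multiplies the cost. Their spectral condition is pointwise, so the two settings are incomparable.
- Accelerated adaptive preconditioning under a bound $\nabla^2f\preceq H$ gives errors of order $1/T^2$ after $T$ steps [13].

Spectral decay has also been exploited for bilinear problems with access to matrix-vector products [11]. Rates faster than $1/T^2$ are the subject of the mismatched-norm problem [8], where both norms are known to the method.

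We borrow a number of ingredients. For additive rank-one updates, flattening at the $(r+1)$-st eigenvalue coincides with Frequent Directions [6] with the removed mass added back, as in [4, 17]. Adapting a metric to gradient differences goes back to Shor [21]. The line search toward a center is from geometric descent [3], and Bubeck and Lee [2] combined it with volumetric centers without proving a faster rate. Our barrier is Vaidya's [22], regularized as in [14], and we aggregate discarded cuts as bundle methods do [12]. What is new is the coupling of these parts and its dimension-free analysis.

Our results concern gradient complexity and memory. As in [5], low-rank eigendecompositions are taken to be exact, and we treat a small convex subproblem in the same way. The constants are large, and we make no empirical claims.

The paper is arranged as follows.

- Section 2 collects preliminaries and explains the difficulty.
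- Section 3 presents the method and its certificate.
- Section 4 bounds the effect of the low-rank updates.
- Section 5 proves the main theorem and its strongly convex version.
- Section 6 shows that the rate is optimal.

## 2 Preliminaries

### 2.1 Notation

We write $\|\cdot\|$ for the Euclidean norm, $\lambda_i(\cdot)$ for the $i$-th largest eigenvalue, $f^*=f(x^*)$, and $(a)_+=\max\{a,0\}$. Throughout, $\tau=1/1296$. The $O(\cdot)$ notation hides absolute constants only.

The method runs in stages. A stage receives a point $x$ and a number $\Delta\le\beta R^2$ with $f(x)-f^*\le\Delta$, and halves this bound. Within a stage we replace $f$ by $u\mapsto\frac4\Delta f(x_0+Ru)$. After this normalization,

$$\|x^*\|\le1,\qquad f(x)-f^*\le4,\qquad \nabla f\text{ is }\kappa\text{-Lipschitz with }\kappa=4\beta R^2/\Delta\ge4,\tag{3}$$

and the goal is to reach error $2$. The parameter $L$ of Assumption 1 becomes $4LR^2/\Delta$.

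### 2.2 Gradient differences and line searches

Along a descent step, the change in the gradient is small on $\mathcal E$ unless the function decreases substantially.

**Lemma 1.** Let Assumption 1 hold, and let $\Pi$ be the orthogonal projector onto $\mathcal E$. If $\langle\nabla f(x'),x'-z\rangle\le0$, then $f(x')\le f(z)$ and
$$\|\Pi(\nabla f(x')-\nabla f(z))\|^2\le2L\,(f(z)-f(x')).$$

*Proof.* The convex function $\phi=f-\langle\nabla f(x'),\cdot\rangle$ is minimized at $x'$ and satisfies Assumption 1. Put $w=\Pi\nabla\phi(z)$. For $L>0$,
$$\phi(x')\le\phi(z-w/L)\le\phi(z)-\|w\|^2/(2L).$$
The hypothesis gives $\phi(z)-\phi(x')\le f(z)-f(x')$, and both claims follow. The case $L=0$ follows by taking a limit. ∎

We use two line searches. Both are bisections, and the proof is in Appendix A.

**Lemma 2.** Suppose (3) holds.

(i) Given $v$, one can find $z$ on the segment $[x,v]$ with $f(z)\le f(x)$ and $\langle\nabla f(z),v-z\rangle\ge-1$, using $O(\log(2+\kappa\|x-v\|^2))$ gradients.

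(ii) Let $f(z)\le f(x)$, $g=\nabla f(z)$, $M\succeq\nu_0I\succ0$ and $g^\top M^{-1}g>1$. Using $O(\log(2+\kappa/\nu_0))$ gradients, one can find $x'$ such that, with $y=\nabla f(x')-g$,
$$\langle\nabla f(x'),x'-z\rangle\le0,\qquad y^\top M^{-1}y\ge\tfrac14,\qquad\|x'-z\|\le8/\sqrt{\nu_0}.$$

### 2.3 The challenge of non-quadratic objectives

In the $k$ directions orthogonal to $\mathcal E$ the function is effectively nonsmooth, which calls for cutting planes. Along $\mathcal E$ we need acceleration. To pay the sum of the two costs, a single potential must measure both kinds of progress.

The second difficulty is that $\mathcal E$ is unknown. A gradient may have a large component in $\mathcal E$ and still yield almost no descent, because the step is blocked by the other directions. Lemma 1 controls only differences of gradients, so we learn a metric from these differences and cut only with gradients that are short in it.

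Finally, both the metric and the set of cuts grow with the number of iterations, which may far exceed $k$. Both must be compressed without invalidating earlier progress.

## 3 The Cutting-Plane Method with Low-Rank Updates

Fix integers $1\le r\le N$. Here $r$ is the rank parameter and $N$ is a guess for the length of the stage. We assume $r<d$, appending dummy variables if necessary.

Call $M\succ0$ *flat* if $\lambda_{r+1}(M)=\lambda_d(M)$, and call this common value $\nu(M)$ its *floor*.

**Definition 1** (low-rank update). Let $M$ be flat, $y\in\mathbb R^d$ and $\eta>0$. Let $VDV^\top$ consist of the top $r$ components in the eigendecomposition of $Y=M+\eta yy^\top$. The updated matrix is
$$M_+=VDV^\top+\lambda_{r+1}(Y)\,(I-VV^\top).$$

This is the update of [5], with the common value chosen so that no eigenvalue decreases.

**Definition 2** (bundle and center). A bundle $\mathcal B$ is a finite family of affine functions $m_s(u)=\langle g_s,v_s-u\rangle$, called cuts. It comes with a quadratic $q$ whose Hessian is $NI$. On $P=\{u:m_s(u)\ge1\text{ for all }s\in\mathcal B\}$, define
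$$W(u)=NI+\sum_{s\in\mathcal B}\frac{g_sg_s^\top}{m_s(u)^2},\qquad G(u)=\tfrac12\log\det\frac{W(u)}N,\qquad F=q+G.$$
The *center* $v$ is the minimizer of $F$ over $P$. The *leverage* of cut $s$ is $\ell_s=g_s^\top W(v)^{-1}g_s/m_s(v)^2$.

By the Cauchy–Binet formula,

$$G(u)=\tfrac12\log\sum_{S\subseteq\mathcal B}c_S\prod_{s\in S}m_s(u)^{-2},\qquad c_S\ge0,\quad c_\emptyset=1.\tag{4}$$

Thus $G$ is convex as a function of the variables $\log m_s$, and also as a function of $u$. Hence $F$ is strongly convex, and the center exists whenever $P\ne\emptyset$. Since the constraints are affine, there are multipliers $\gamma_s\ge0$ with

$$\nabla q(v)+\sum_s\Big(\frac{\ell_s}{m_s(v)}+\gamma_s\Big)g_s=0,\qquad\gamma_s(m_s(v)-1)=0.\tag{5}$$

To *drop* cut $s$ means to remove it from $\mathcal B$ and to replace $q$ by

$$q^-(u)=q(u)-\ell_s\frac{m_s(u)}{m_s(v)}-\gamma_s(m_s(u)-1).\tag{6}$$

Our certificate of convergence is the inequality

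$$F(v)+\tfrac N2(\|v\|-1)_+^2>U,\qquad\text{where }U=\tfrac N2+\tfrac12\log\det\Big(I+\tfrac1N\sum_{s\in\mathcal B}g_sg_s^\top\Big).\tag{7}$$

**Algorithm 1** (one attempt to halve the error)

*Input:* a point $x$ satisfying (3), and integers $1\le r\le N$.

*Initialization:* $M=\frac{\tau N}4I$, $\mathcal B=\emptyset$, $q(u)=\frac N2\|u\|^2$.

Repeat:

1. If $P=\emptyset$, return $x$ with *success*. Otherwise compute the center $v$. While some cut has leverage below $\tau$, drop it and recompute the center.
2. If (7) holds, return $x$ with *success*.
3. Compute $z$ by Lemma 2(i), and let $g=\nabla f(z)$.
4. (*Cut step.*) If $g^\top M^{-1}g\le1$, add the cut $m(u)=\langle g,v-u\rangle$ and set $x\leftarrow z$.
5. (*Metric step.*) Otherwise compute $x'$ and $y$ by Lemma 2(ii), set $x\leftarrow x'$, and update $M$ by Definition 1 with $\eta=r/N$. If now $\nu(M)>\tau N/2$, return $x$ with *failure*.

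**Algorithm 2** (low-rank method for Problem (1))

*Input:* $x_0$, $R$, $\epsilon$, and a memory budget $\bar r\ge1$.

*Initialization:* $x=x_0$, $\Delta=R\|\nabla f(x_0)\|$.

While $\Delta>\epsilon$:

1. Normalize as in (3).
2. For $N=1,2,4,\dots$, run Algorithm 1 from the current point with $r=\min\{N,\bar r\}$, until it succeeds.
3. Set $\Delta\leftarrow\Delta/2$.

Return $x$.

The matrix $M$ is stored as $r$ eigenpairs and its floor. Since $Y-\nu(M)I$ has rank at most $r+1$, an update takes $O(dr^2)$ operations. By (5), the center differs from the minimizer of $q$ by a combination of the vectors $g_s$. It is therefore the solution of a convex program in $|\mathcal B|$ variables, specified by inner products of stored vectors. We show in Section 4 that $|\mathcal B|=O(r)$.

### 3.1 Progress of the centers and computing certificates

Nothing in this subsection uses Assumption 1. Write $F^*=\min_PF$, with $F^*=\infty$ if $P=\emptyset$. For a point $u$, put $h=u-v$ and $\rho_s=m_s(u)/m_s(v)$.

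Expanding $q$ around $v$ and using (5) gives, for every $u$,

$$q(u)=q(v)+\tfrac N2\|h\|^2+\sum_s\ell_s(\rho_s-1)+\sum_s\gamma_s(m_s(u)-1).\tag{8}$$

At $v$, the derivative of $G$ with respect to $\log m_s$ is $-\ell_s$. Convexity in these variables gives

$$G(u)\ge G(v)-\sum_s\ell_s\log\rho_s\qquad(u\in P).\tag{9}$$

Adding (8) and (9), we obtain

$$F(u)-F(v)\ge\tfrac N2\|h\|^2+\sum_s\ell_s(\rho_s-1-\log\rho_s)\qquad(u\in P).\tag{10}$$

**Lemma 3.** If all leverages are at least $\tau$, then adding any cut $m(u)=\langle g,v-u\rangle$ increases $F^*$ by at least $3\tau$.

*Proof.* Let $u\in P$ satisfy $m(u)\ge1$. The new objective at $u$ is

$$F^+(u)=F(u)+\tfrac12\log\Big(1+\frac{g^\top W(u)^{-1}g}{m(u)^2}\Big).\tag{11}$$

Let $\xi=\max_s|\rho_s-1|$, with $\xi=0$ for an empty bundle, and define
$$\theta^2=h^\top W(v)h=N\|h\|^2+\sum_s(\rho_s-1)^2,\qquad Q=N\|h\|^2+\sum_s\ell_s(\rho_s-1)^2 .$$
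Then $Q\ge\tau\theta^2$. The Cauchy–Schwarz inequality gives $(\rho_s-1)^2\le\ell_s\theta^2$. Applying this to an index attaining $\xi$, we get
$$\xi^4\le\ell_s\xi^2\theta^2\le Q^2/\tau,\qquad\text{that is,}\qquad Q\ge\xi^2/36 .$$
Since $\rho-1-\log\rho\ge(\rho-1)^2/(2\max\{1,\rho\})$ for $\rho>0$, inequality (10) yields
$$F(u)-F(v)\ge\frac{Q}{2(1+\xi)}.$$
We distinguish three cases.

- If $\xi\ge\frac12$, then $F(u)-F(v)\ge\frac{\xi^2}{72(1+\xi)}\ge\frac1{432}=3\tau$.
- If $\xi<\frac12$ and $\theta^2\ge9$, then $F(u)-F(v)\ge\tau\theta^2/3\ge3\tau$.
- If $\xi<\frac12$ and $\theta^2<9$, then $W(u)\preceq4W(v)$ and $m(u)^2\le\theta^2\,g^\top W(v)^{-1}g$. The last term of (11) is therefore at least $\frac12\log(1+\frac1{36})>3\tau$.

In each case $F^+(u)\ge F(v)+3\tau$. ∎

**Lemma 4.** Dropping a cut $s$ with $\ell_s<\tau$ decreases $F^*$ by at most $2\tau$.

*Proof.* Let $W^-=W(v)-g_sg_s^\top/m_s(v)^2$, so that $(1-\ell_s)W(v)\preceq W^-\preceq W(v)$. For $j\ne s$, let $\ell_j'=g_j^\top(W^-)^{-1}g_j/m_j(v)^2$. Then
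$$0<\ell_j\le\ell'_j\le\frac{\ell_j}{1-\ell_s}.$$
The sum of all leverages is $\operatorname{Tr}(I-NW(v)^{-1})$, which does not increase when $W(v)$ is replaced by $W^-$. Hence $\sum_{j\ne s}(\ell_j'-\ell_j)\le\ell_s$.

Let $u$ satisfy the remaining constraints. By (6) and (8),
$$q^-(u)\ge q(v)-\ell_s+\sum_{j\ne s}\ell_j(\rho_j-1).$$
The argument for (9), applied to the smaller bundle at the point $v$, gives
$$G^-(u)\ge G(v)+\tfrac12\log(1-\ell_s)-\sum_{j\ne s}\ell_j'\log\rho_j .$$
Minimizing over $\rho_j>0$ and using $\log a\le a-1$, we have
$$\ell_j(\rho_j-1)-\ell_j'\log\rho_j\ \ge\ \ell_j'-\ell_j-\ell_j'\log\frac{\ell_j'}{\ell_j}\ \ge\ -\frac{(\ell_j'-\ell_j)^2}{\ell_j}\ \ge\ -\frac{\ell_s}{1-\ell_s}(\ell_j'-\ell_j).$$
Summing these bounds,
$$q^-(u)+G^-(u)\ge F(v)-\ell_s+\tfrac12\log(1-\ell_s)-\frac{\ell_s^2}{1-\ell_s}\ge F(v)-2\tau.\qquad∎$$

Initially $F^*=0$, and there are never more drops than additions. Therefore

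$$F^*\ge\tau T_c\qquad\text{after }T_c\text{ cut steps.}\tag{12}$$

**Lemma 5** (certificate). The value $f(x)$ never increases during Algorithm 1. If the algorithm returns with success, then $f(x)-f^*\le2$.

*Proof.* Monotonicity follows from Lemmas 1 and 2. Suppose the current point has error greater than $2$. Then so did every point $z$ at which a cut was generated. Every cut added so far thus satisfies
$$m(x^*)=\langle g,v-z\rangle+\langle g,z-x^*\rangle\ge-1+f(z)-f^*>1 .$$
In particular $x^*\in P$, so $P\neq\emptyset$. By (6), no drop has increased $q(x^*)$, so $q(x^*)\le N/2$. It follows that $F(x^*)\le U$. By (10),
$$U\ge F(v)+\tfrac N2\|x^*-v\|^2\ge F(v)+\tfrac N2(\|v\|-1)_+^2 .$$
So (7) fails, and the algorithm does not report success. ∎

## 4 Provable Bounds on the Low-Rank Updates

The next lemma contains all that we need about Definition 1. Part (iii) is the standard argument for Frequent Directions [6].

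**Lemma 6.** Let $M_0=\nu_0I$, and let $M_j$ be the low-rank update of $M_{j-1}$ with vector $y_j$, for $j=1,\dots,T$. Then:

(i) $M_j\succeq M_{j-1}$ for all $j$.

(ii) $\displaystyle\sum_{j\le T}\log(1+\eta\,y_j^\top M_{j-1}^{-1}y_j)\le(r+1)\log\Big(1+\frac\eta{\nu_0}\sum_{j\le T}\|y_j\|^2\Big)$.

(iii) For every orthogonal projector $\Pi$ of rank $d-k$ with $k\le r$,
$$\nu(M_T)\le\nu_0+\frac{\eta}{r+1-k}\sum_{j\le T}\|\Pi y_j\|^2 .$$

*Proof.* Consider one update, with floors $\nu$ before and $\nu_+$ after. Since $Y-\nu I$ is positive semidefinite of rank at most $r+1$, we have $\lambda_i(Y)=\nu$ for $i>r+1$. The update raises these eigenvalues to $\nu_+=\lambda_{r+1}(Y)$ and leaves the top $r+1$ unchanged. Hence $M_+\succeq Y\succeq M$, which is (i).

It also follows that
$$1+\eta\,y^\top M^{-1}y=\frac{\det Y}{\det M}=\prod_{i\le r+1}\frac{\lambda_i(M_+)}{\lambda_i(M)},\qquad\lambda_1(M_+)\le\lambda_1(M)+\eta\|y\|^2 .$$
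Taking logarithms and telescoping proves (ii).

Let $\Pi'$ be the projector onto the top $r+1$ eigenvectors of $Y$. Then
$$M_+-\nu_+I=(M-\nu I)+\eta yy^\top-(\nu_+-\nu)\Pi' .$$
Take the trace against $\Pi$, use $\operatorname{Tr}(\Pi\Pi')\ge r+1-k$, and sum over the updates. Since $M_T-\nu(M_T)I\succeq0$, this proves (iii). ∎

Monotonicity is what bounds the memory. All cuts in the bundle, however old, are short in the same flat matrix.

**Lemma 7.** Whenever Algorithm 1 reaches step 2, we have $|\mathcal B|\le2r/\tau$.

*Proof.* By step 4 and Lemma 6(i), every cut in the bundle satisfies $g_s^\top M^{-1}g_s\le1$ for the current $M$. Let $\Pi_M$ project onto the span of its bottom $d-r$ eigenvectors. The algorithm has not failed, so
$$\|\Pi_Mg_s\|^2\le\nu(M)\le\tau N/2 .$$
Put $S=W(v)-NI$. Since $m_s(v)\ge1$, Ky Fan's principle gives
$$\sum_{i>r}\lambda_i(S)\le\operatorname{Tr}(\Pi_MS)\le|\mathcal B|\,\tau N/2 .$$
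All leverages are at least $\tau$ after step 1. Therefore
$$\tau|\mathcal B|\le\sum_s\ell_s=\sum_{i=1}^d\frac{\lambda_i(S)}{N+\lambda_i(S)}\le r+\frac\tau2|\mathcal B|.\qquad∎$$

We can now analyze a complete attempt.

**Lemma 8.** Under (3), Algorithm 1 stops after $O(N\log\kappa)$ iterations, and every center that reaches step 3 has norm $O(\sqrt{\log\kappa})$. If the normalized function satisfies Assumption 1 with parameters $(k,\hat L)$, where $2k\le r$ and $N\ge288\sqrt{\hat L}$, then the algorithm succeeds.

*Proof.* We first count cut steps. Every $g_s$ is a gradient at a point of error at most $4$, so $\|g_s\|^2\le8\kappa$. By Hadamard's inequality for the Gram matrix and Lemma 7,
$$U\le\frac N2+\frac r\tau\log(1+8\kappa)=O(N\log\kappa).$$
Step 3 is reached only if (7) fails. In that case (12) gives
$$\tau T_c+\tfrac N2(\|v\|-1)_+^2\le U .$$
This bounds the number of cut steps by $O(N\log\kappa)$, and $\|v\|$ by $O(\sqrt{\log\kappa})$.

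Next we count metric steps. The total decrease of $f$ is at most $4$. Applying Lemma 1 with parameters $(0,\kappa)$ and $(k,\hat L)$ gives

$$\sum_j\|y_j\|^2\le8\kappa,\qquad\sum_j\|\Pi y_j\|^2\le8\hat L .\tag{13}$$

Since $\eta\le1$, Lemma 2(ii) shows that each metric step contributes at least $\log(1+\eta/4)\ge\eta/5$ to the left side of Lemma 6(ii). With $\eta=r/N$ and $\nu_0=\tau N/4$, the number of metric steps is at most
$$\frac{5(r+1)}{\eta}\log\Big(1+\frac{32\kappa}\tau\Big)=O(N\log\kappa).$$

Finally, if $2k\le r$, then Lemma 6(iii) and (13) give, at all times,
$$\nu(M)\le\frac{\tau N}4+\frac rN\cdot\frac{8\hat L}{r/2}=\frac{\tau N}4+\frac{16\hat L}N .$$
This is at most $\tau N/2$ when $N^2\ge64\hat L/\tau=288^2\hat L$. So the algorithm cannot fail. ∎

## 5 Provable Convergence with Limited Memory

**Theorem 1.** Let $\Lambda=\log(2+\beta R^2/\epsilon)$. Algorithm 2 returns a point $x$ with $f(x)-f^*\le\epsilon$, and stores $O(\bar r)$ vectors in $\mathbb R^d$ and $O(\bar r^2)$ scalars. For every pair $(k,L)$ with $2k\le\bar r$ for which Assumption 1 holds, the number of gradient evaluations is
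$$O\Big((k+1)\Lambda^3+\sqrt{\frac{LR^2}\epsilon}\;\Lambda^2\Big).$$

*Proof.* Initially $f(x_0)-f^*\le R\|\nabla f(x_0)\|=\Delta\le\beta R^2$. By Lemma 5, a failed attempt preserves the bound $f(x)-f^*\le\Delta$, and a successful one halves it. So the output is $\epsilon$-optimal and there are $O(\Lambda)$ stages. In each of them $\log\kappa=O(\Lambda)$. The memory bound follows from Lemma 7.

In a stage with parameter $\Delta$, the normalized function satisfies Assumption 1 with $\hat L=4LR^2/\Delta$. By Lemma 8, an attempt succeeds as soon as
$$N\ge\max\{2k,\ 576\sqrt{LR^2/\Delta}\}.$$
Since $N$ doubles, the values tried in this stage sum to $O(1+k+\sqrt{LR^2/\Delta})$. The parameters $\Delta$ decrease geometrically and exceed $\epsilon$. By Lemma 8, the total number of iterations is therefore

$$O\Big(\big((k+1)\Lambda+\sqrt{LR^2/\epsilon}\big)\Lambda\Big).\tag{14}$$

It remains to show that an iteration costs $O(\Lambda)$ gradients. For the search in step 5 this follows from Lemma 2(ii), since $\nu_0\ge\tau/4$. For step 3 we must bound $\|x-v\|$ in normalized coordinates, which are the same in all stages.

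The point $x$ starts at the origin. It moves either toward a center of norm $O(\sqrt\Lambda)$, or by at most $8/\sqrt{\nu_0}=O(1)$. Applying (14) with the pair $(0,\beta)$ shows that the number of moves is polynomial in $2+\beta R^2/\epsilon$. Hence so is $\|x-v\|$, and Lemma 2(i) completes the proof. ∎

The following corollary extends (2) beyond quadratics. We set $\lambda_{d+1}(H)=0$.

**Corollary 1.** Suppose that, for some unknown $H\succeq0$ and all $x,h$,
$$f(x+h)\le f(x)+\langle\nabla f(x),h\rangle+\tfrac12h^\top Hh .$$
Then Algorithm 2 uses
$$\tilde O\Big(1+\min_{k\le\min\{d,\,\bar r/2\}}\big\{k+\sqrt{\lambda_{k+1}(H)R^2/\epsilon}\big\}\Big)$$
gradients. In particular, if $\operatorname{Tr}H\le\sigma$ and $\bar r\ge2(\sigma R^2/\epsilon)^{1/3}$, it uses $\tilde O\big(1+(\sigma R^2/\epsilon)^{1/3}\big)$ gradients.

*Proof.* Take $\mathcal E$ to be the span of the bottom $d-k$ eigenvectors of $H$. For the second claim, use $\lambda_{k+1}(H)\le\sigma/(k+1)$ with $k=\min\{d,\lfloor(\sigma R^2/\epsilon)^{1/3}\rfloor\}$. ∎

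For logistic regression with data in the unit ball one can take $\sigma=1/4$. If a minimizer lies within distance $R$, the error after $T$ gradients is then $\tilde O(R^2/T^3)$, compared with $O(R^2/T^2)$ for the accelerated gradient method.

Under strong convexity, we move the reference point $x_0$ at the start of every stage.

**Theorem 2.** Let $f$ be $\alpha$-strongly convex with $\alpha$ known, and let $\Delta_0=\|\nabla f(x_0)\|^2/(2\alpha)>\epsilon$. Run Algorithm 2 from $\Delta=\Delta_0$, setting $x_0\leftarrow x$ and $R\leftarrow\sqrt{2\Delta/\alpha}$ at the start of each stage. It returns an $\epsilon$-optimal point within the memory bound of Theorem 1. For every pair $(k,L)$ as in Theorem 1, the number of gradient evaluations is
$$O\Big(\Big(1+k+\sqrt{\frac L\alpha}\Big)\log^2\frac{2\beta}\alpha\ \log\frac{2\Delta_0}\epsilon\Big).$$

*Proof.* Strong convexity gives $f(x_0)-f^*\le\Delta_0$, and it shows that each new value of $R$ is valid. In every stage $\kappa=8\beta/\alpha$ and $\hat L=8L/\alpha$. By Lemma 8, a stage has $O((1+k+\sqrt{L/\alpha})\log\kappa)$ iterations.

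Each stage starts at the origin of its own coordinates and, by the same bound with the pair $(0,\beta)$, makes $O(\sqrt\kappa\log\kappa)$ moves. As in the proof of Theorem 1, every line search therefore costs $O(\log\kappa)$ gradients. There are $\lceil\log_2(\Delta_0/\epsilon)\rceil$ stages. ∎

## 6 Optimality for Every Spectrum

We use the classical lower bound of Nemirovski and Yudin [18, 19] in the following form. There are an absolute constant $c>0$ and an absolute integer $C$ such that the following holds for all $T\ge1$ and $\beta',R>0$. For every deterministic method making $T$ first-order queries, some convex quadratic on $\mathbb R^{CT}$, with Hessian at most $\beta'I$ and a minimizer within distance $R$ of the starting point, forces an error of at least $c\beta'R^2/T^2$.

**Theorem 3.** Let $H=\operatorname{diag}(\lambda_1,\dots,\lambda_d)$ with $\lambda_1\ge\dots\ge\lambda_d\ge\lambda_{d+1}=0$. Suppose a deterministic method, which may depend on $H$, makes $T\ge1$ first-order queries. Suppose it finds an $\epsilon$-optimal point of every convex quadratic that has Hessian at most $H$ and a minimizer within distance $R$. Then
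$$T=\Omega\Big(\min_{0\le k\le d}\big\{k+\sqrt{\lambda_{k+1}R^2/\epsilon}\big\}\Big).$$

*Proof.* Let $k=CT$. If $k\ge d$ or $\lambda_{k+1}=0$, the minimum is at most $k$. Otherwise apply the classical bound with $\beta'=\lambda_{k+1}$ to quadratics that depend only on the first $k$ coordinates. Their Hessians are at most $H$, so $\epsilon\ge c\lambda_{k+1}R^2/T^2$. The minimum is therefore at most $(C+c^{-1/2})T$. ∎

Together with Corollary 1 for $\bar r=2d$, this determines the deterministic gradient complexity for every spectrum, up to logarithmic factors. Up to these factors, general convex functions with Hessians dominated by an unknown $H$ are no harder than quadratics with Hessians dominated by a known one.

## Appendix A: The Line Searches

*Proof of Lemma 2.* Let $\varphi$ be a convex function with $K$-Lipschitz derivative, and suppose $\varphi'(0)<-b<0<\varphi'(\bar t)$. Bisect $[0,\bar t]$, keeping $\varphi'<-b$ at the left endpoint and $\varphi'>0$ at the right endpoint. Such an interval always has length greater than $b/K$. So a point $t$ with $\varphi'(t)\in[-b,0]$ is found within $O(\log(2+K\bar t/b))$ steps.

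(i) Let $\varphi(t)=f(x+t(v-x))$. If $\varphi'(1)\le0$, take $z=v$. Otherwise, if $\varphi'(0)\ge-1$, take $z=x$. In the remaining case, bisect with $b=\bar t=1$ and $K=\kappa\|v-x\|^2$, and take $z=x+t(v-x)$. Then $\varphi'(t)\le0$ gives $f(z)\le f(x)$, and
$$\langle\nabla f(z),v-z\rangle=(1-t)\varphi'(t)\ge-1 .$$

(ii) Let $p=-M^{-1}g$, $\omega=g^\top M^{-1}g>1$ and $\varphi(t)=f(z+tp)$. Then $\varphi'(0)=-\omega$ and $\|p\|^2\le\omega/\nu_0$. By convexity,
$$-t\varphi'(t)\le\varphi(0)-\varphi(t)\le4 ,$$
so $\varphi'(\bar t)\ge-\omega/2$ at $\bar t=8/\omega$. If $\varphi'(\bar t)\le0$, take $t=\bar t$. Otherwise bisect with $b=\omega/2$ and $K=\kappa\omega/\nu_0$, for which $K\bar t/b\le16\kappa/\nu_0$.

In both cases $\varphi'(t)\in[-\omega/2,0]$. Put $x'=z+tp$. Then
$$\langle\nabla f(x'),x'-z\rangle=t\varphi'(t)\le0,\qquad\|x'-z\|\le\frac8\omega\sqrt{\frac\omega{\nu_0}}\le\frac8{\sqrt{\nu_0}} .$$
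Finally, $\langle y,p\rangle=\varphi'(t)-\varphi'(0)\ge\omega/2$ and $p^\top Mp=\omega$. The Cauchy–Schwarz inequality gives $y^\top M^{-1}y\ge\omega/4\ge1/4$. ∎
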